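\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\def\cN{\mathcal{N}}\def\cM{\mathcal{M}}\def\cD{\mathcal{D}}
\def\cA{\mathcal{A}}\def\cJ{\mathcal{J}}\def\cG{\mathcal{G}}
\def\cE{\mathcal{E}}\def\cL{\mathcal{L}}\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}\def\CC{\mathbb{C}}\def\EE{\mathbb{E}}
\def\Tr{\operatorname{Tr}}\def\id{\operatorname{id}}
\def\supp{\operatorname{supp}}\def\vect{\operatorname{vec}}
\def\ee{\varepsilon}

\title{Zero capacity of large noisy random channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Haar random quantum channel on $\CC^d$ with $k$ Kraus operators has
positive quantum capacity if $k<d$. The two classical tests for zero
capacity, antidegradability and positivity of the partial transpose, only
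apply when $k$ is of order $d^2$. This paper determines the exponent of the
true threshold in the presence of weak depolarizing noise.

We first prove a deterministic criterion. If a channel contains the
completely depolarizing channel with weight $t$, and differs from it by at
most $\sqrt{t/d}$ as an operator on Hilbert--Schmidt space, then its quantum
and private capacities are exactly zero. A Haar random channel followed by
noise of strength $t$ passes this test once $k\ge Cd/t$. If $t$ tends to zero
more slowly than every negative power of $d$, the threshold is therefore
$k=d^{1+o(1)}$. These channels are asymptotically as far from both classical
zero-capacity classes as any channel can be. An explicit example is also
given. The capacity of the exactly noiseless Haar channel is not decided
here. We show that this case is different, because it can be activated by an
erasure channel.
\end{abstract}

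\section{Introduction}
A classical channel can carry information whenever its output depends on its
input. For quantum channels it is hard even to decide whether the capacity is
zero. The capacity is a limit over many channel uses, and no bounded number
of uses suffices to detect that it is positive \cite{Cubitt}. For a long time
only two classes of channels were known to have zero quantum capacity: the
antidegradable channels, and those with positive partial transpose (PPT)
\cite{SmithSmolin}.

The standard model for a typical channel is
\begin{equation}\label{eq:haar}
\cM(\rho)=\Tr_{\CC^k}(V\rho V^*),
\end{equation}
where $V:\CC^d\to\CC^d\otimes\CC^k$ is a Haar distributed isometry. Singh and
Datta \cite{SinghDatta} proved that $\cM$ almost surely has positive capacity
if $k<d$, and asked what happens for $k\ge d$. The classical tests say little
about this. For the closely related random induced states, Aubrun
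\cite{Aubrun} showed that the PPT property sets in at $k=4d^2$. Lancien
\cite{Lancien} showed that two-extendibility, the counterpart of
antidegradability, also requires $k$ of order $d^2$.

Zhu and Wang \cite{ZhuWang} recently found a third mechanism. The capacity
vanishes if the environment can estimate every observable of the receiver
without bias and with no larger variance, even in the presence of a reference
system. They verified this for a qutrit channel which is neither PPT nor
antidegradable. Further low-dimensional families were treated by Hirche
\cite{Hirche}, and others by an extension of the PPT test in \cite{GPPT}. To
our knowledge no previous result gives exactly zero capacity for
\eqref{eq:haar}, or for weakly depolarized versions of it, when $k=o(d^2)$.

In this paper we construct estimators of the kind required in \cite{ZhuWang}
for a general channel which contains some depolarizing noise. The price of
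the construction is governed by a single singular value of the channel, the
one which measures its quality as a quantum expander. For \eqref{eq:haar}
this singular value is essentially the norm of a Gaussian block matrix. In
this way we answer the question of Singh and Datta, up to a factor
$d^{o(1)}$ in $k$, for channels with a vanishing but nonzero amount of noise.
The transition occurs near $k=d$, not near $k=d^2$.

Section~\ref{sec:pre} fixes notation and recalls the tools. The theorems are
stated in Section~\ref{sec:statements} and proved in Section~\ref{sec:proof}.
Section~\ref{sec:results} works out two examples and discusses the limits of
the method, and Section~\ref{sec:conclusion} concludes.

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
All spaces are finite dimensional. We use the following symbols.
\begin{tabbing}
\hspace{2.2cm}\=\kill
$\cL(A)$\>linear operators on $A$, with matrix units $e_{ij}$\\
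$\|\cdot\|$, $\|\cdot\|_2$\>operator norm and Hilbert--Schmidt norm\\
$\|\cdot\|_{2\to2}$\>norm of a map between Hilbert--Schmidt spaces\\
$\cN^*$\>adjoint of the map $\cN$\\
$\cN_R$\>$\cN\otimes\id_R$, for a reference system $R$\\
$X^\Gamma$\>partial transpose on the output system\\
$\log$\>logarithm to base $2$\\
$C$\>an absolute constant, which may change from line to line
\end{tabbing}
Identity operators on tensor factors are usually omitted.

\subsection{Capacities and the less noisy order}
An isometry $V:A\to B\otimes E$ defines a channel $\cN(\rho)=\Tr_EV\rho V^*$
and its complement $\cN^c(\rho)=\Tr_BV\rho V^*$. The complement is unique up
to an isometry on $E$. The Choi state of $\cN$ is the image under $\cN_A$ of
the maximally entangled state. The channel is \emph{PPT} if this state has a
positive partial transpose. It is \emph{antidegradable} if it is obtained
from $\cN^c$ by applying a further channel.

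We need the following facts on the quantum capacity $Q$ and the private
capacity $P$ \cite{Devetak}. Let $P^{(1)}(\cN)$ be the supremum of
$I(U;B)-I(U;E)$ over finite input ensembles with label $U$, and let $H$ be
the von Neumann entropy. Then, for every state $\rho$,
\begin{equation}\label{eq:cap}
H(\cN(\rho))-H(\cN^c(\rho))\le Q(\cN)\le P(\cN)
=\sup_n\frac1nP^{(1)}(\cN^{\otimes n}).
\end{equation}

We write $\cN\preceq\cN^c$ if the relative entropy satisfies
\begin{equation}\label{eq:order}
D(\cN_R(\rho)\|\cN_R(\sigma))\le D(\cN^c_R(\rho)\|\cN^c_R(\sigma))
\end{equation}
for all $R$ and all states $\rho,\sigma$ on $A\otimes R$. This is the
completely less noisy order \cite{Watanabe,HRF}. Antidegradable channels have
this property by data processing. It passes to tensor products: replace one
factor at a time, and put the outputs of the other factors into $R$. Since
$I(U;B)$ is an average of relative entropies, \eqref{eq:cap} gives
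\begin{equation}\label{eq:zero}
\cN\preceq\cN^c\quad\Longrightarrow\quad P(\cN\otimes\cA)=Q(\cN\otimes\cA)=0
\quad\text{for all antidegradable }\cA.
\end{equation}

\subsection{Gaussian matrices and decoupling}
A \emph{standard Gaussian matrix} has independent circular complex Gaussian
entries of variance one. If $Y$ is such a matrix, of size $m\times n$ with
$m\ge n$, then for $s>0$ all its singular values lie in
\begin{equation}\label{eq:sing}
\bigl[\sqrt m-C(\sqrt n+s),\ \sqrt m+C(\sqrt n+s)\bigr]
\end{equation}
with probability at least $1-2e^{-s^2}$ \cite[Chapter 6]{AubrunSzarek}. Any
$m\times n$ random matrix $X$ with centered, jointly Gaussian entries
satisfies \cite[Theorem 4.1.1]{Tropp}
\begin{equation}\label{eq:nck}
\EE\|X\|\le C\sqrt{\log(m+n)}\,
\max\bigl(\|\EE XX^*\|,\|\EE X^*X\|\bigr)^{1/2}.
\end{equation}

Let $g,g'$ be independent copies of a centered Gaussian vector, and let
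$\beta$ be a real bilinear map into a normed space. The vectors
$u=(g+g')/\sqrt2$ and $v=(g-g')/\sqrt2$ are again independent copies of $g$,
and $\beta(g,g)-\beta(g',g')=\beta(u,v)+\beta(v,u)$. Jensen's inequality
therefore yields, for $q\ge1$,
\begin{equation}\label{eq:dec}
\|\beta(g,g)-\EE\beta(g,g)\|_{L^q}\le2\|\beta(g,g')\|_{L^q}.
\end{equation}

\section{Statement of the Theorems}\label{sec:statements}
\subsection{Channels containing depolarizing noise}
\begin{notation}
For channels with output space $B=\CC^b$, let $\cD(\rho)=\Tr(\rho)I/b$ be the
completely depolarizing channel. For a channel $\cM$ and $0\le t\le1$, put
$$\cM_t=(1-t)\cM+t\cD.$$
Thus $\cM_t$ is $\cM$ followed by depolarizing noise of strength $t$.
\end{notation}

\begin{theorem}\label{thm:criterion}
Let $\cM$ be any channel with output dimension $b$, let $0<t\le1$, and put
$\cN=\cM_t$. If
\begin{equation}\label{eq:criterion}
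b\,\|\cN-\cD\|_{2\to2}^2\le t,
\end{equation}
then $\cN\preceq\cN^c$. In particular $Q(\cN)=P(\cN)=0$, and both capacities
remain zero after tensoring with any antidegradable channel.
\end{theorem}

The idea of the proof is as follows. Put $\lambda=\|\cN-\cD\|_{2\to2}$. On the
noisy branch of the channel the environment holds the whole input. Using
this branch coherently, it can reproduce any observable of the receiver. The
excess variance is of size $(b/t)\lambda^4$, because the map $\cN-\cD$ enters
the error twice. The same branch forces on the receiver an excess variance
of size $t/b$. Comparing the two gives \eqref{eq:criterion}.

\subsection{The threshold for random channels}
From now on $\cM$ is the random channel \eqref{eq:haar}, unless stated
otherwise.

\begin{theorem}\label{thm:threshold}
There is an absolute constant $C_0$ such that, for all $d\ge2$ and $k\ge C_0$,
the following hold with probability at least $1-4e^{-d}$, simultaneously for
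all $0<t\le1$.
\begin{enumerate}
\item If $k\ge C_0d/t$, then $P(\cM_t\otimes\cA)=Q(\cM_t\otimes\cA)=0$ for
every antidegradable $\cA$. In particular $P(\cM_t)=Q(\cM_t)=0$.
\item $Q(\cM_t)\ge\log(d/k)-2t\log d-2$.
\end{enumerate}
\end{theorem}

The second part is the usual lower bound by the coherent information. It
shows that the first part has the right order. For example, with
$t=1/\log d$ the capacity is positive for $C_0\le k<d/16$ and zero for
$k\ge C_0d\log d$. More generally, if $t\to0$ and $\log(1/t)=o(\log d)$, then
the threshold is $k=d^{1+o(1)}$.

\subsection{Comparison with the classical tests}
We measure distances between channels by one half of the diamond norm. No
distance exceeds $1$. Moreover, every channel $\cN$ is within $1/2$ of an
antidegradable channel, namely $(\cN+\cD)/2$.

\begin{theorem}\label{thm:far}
Let $d,k\to\infty$ with $k\log d=o(d^2)$. With probability tending to one,
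and uniformly in $0\le t\le1$, the channel $\cM_t$ has distance at least
$1-t-o(1)$ from the PPT channels, and distance at least $1/2-t-o(1)$ from the
antidegradable channels.
\end{theorem}

If $d\ll k\ll d^2/\log d$ and $t=C_0d/k$, we thus obtain channels of zero
capacity for which both distances are asymptotically maximal. Their
incapacity cannot be explained, even approximately, by closeness to one of
the two classes.

Finally, the first part of Theorem~\ref{thm:threshold} does not extend to
$t=0$. Recall that the erasure channel with erasure probability $1/2$ is its
own complement, and hence antidegradable.

\begin{theorem}\label{thm:noiseless}
Under the assumptions of Theorem~\ref{thm:far}, with probability tending to
one we have $P(\cM\otimes\cE)>0$ for an erasure channel $\cE$ with erasure
probability $1/2$ and input dimension at most $d+d^3$.
\end{theorem}

\section{Proof of the Main Theorems}\label{sec:proof}
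\subsection{Proof of Theorem \ref{thm:criterion}}
We start from the following form of the criterion of Zhu and Wang
\cite{ZhuWang}. For completeness we give a proof, based on the variational
formula for relative entropy of Kosaki \cite{Kosaki}.

\begin{lemma}\label{lem:lift}
Let $V:A\to B\otimes E$ be an isometry defining $\cN$. Let
$\cJ:\cL(B)\to\cL(E)$ be linear, with $\cJ(I)=I$ and $\cJ(X^*)=\cJ(X)^*$.
Suppose that
\begin{equation}\label{eq:lift}
\|\cJ_R(X)V\psi\|\le\|XV\psi\|
\end{equation}
for all $R$, all $X\in\cL(B\otimes R)$ and all $\psi\in A\otimes R$. Then
$\cN\preceq\cN^c$.
\end{lemma}

\begin{proof}
For states $\rho,\sigma$ and $s>0$ define
$$m_s(\rho,\sigma)=\min_{X+Y=I}\bigl\{\Tr\rho\,Y^*Y+s^{-1}\Tr\sigma XX^*\bigr\}.$$
Let $(p_i,u_i)$ and $(q_j,v_j)$ be the eigenvalues and eigenvectors of $\rho$
and $\sigma$. Minimizing separately over each entry $\langle v_j,Xu_i\rangle$
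gives
$$m_s(\rho,\sigma)=\sum_{i,j}|\langle v_j,u_i\rangle|^2\frac{p_iq_j}{sp_i+q_j},$$
with $0/0=0$. We also have
$\int_0^\infty\bigl(\frac p{1+s}-\frac{pq}{sp+q}\bigr)\frac{ds}s=p\ln(p/q)$.
Hence, in natural units and including the value $+\infty$,
\begin{equation}\label{eq:kosaki}
D(\rho\|\sigma)=\int_0^\infty\Bigl(\frac1{1+s}-m_s(\rho,\sigma)\Bigr)\frac{ds}s.
\end{equation}

Now let $\rho,\sigma$ be states on $A\otimes R$, and let $X+Y=I$ on
$B\otimes R$. Then $\cJ_R(X)+\cJ_R(Y)=I$. Apply \eqref{eq:lift} to $Y$ and the
eigenvectors of $\rho$, and to $X^*$ and the eigenvectors of $\sigma$. This
shows that
$$m_s(\cN^c_R(\rho),\cN^c_R(\sigma))\le m_s(\cN_R(\rho),\cN_R(\sigma)),$$
and \eqref{eq:order} follows from \eqref{eq:kosaki}.
\end{proof}

We now construct $\cJ$. Put $\Delta=\cN-\cD$ and
$\lambda=\|\Delta\|_{2\to2}=\|\Delta^*\|_{2\to2}$. Note that $\Delta^*(I)=0$,
since $\cN$ and $\cD$ both preserve the trace.

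Let $V_1:A\to B\otimes E_1$ be an isometry defining $\cM$. The channel $\cD$
is defined by
$$V_0\psi=b^{-1/2}\sum_{j=1}^b|j\rangle\otimes(|j\rangle\otimes\psi)\in B\otimes E_0,
\qquad E_0=\CC^b\otimes A.$$
So $\cN$ is defined by $V=\sqrt t\,V_0\oplus\sqrt{1-t}\,V_1$, with
$E=E_0\oplus E_1$. Write $V=\sum_j|j\rangle\otimes K_j$ with $K_j:A\to E$, and
define $L_j:A\to E$ by
$$L_j\psi=\sqrt{b/t}\;|j\rangle\otimes\psi\in E_0.$$
These operators satisfy
\begin{equation}\label{eq:KL}
K_i^*K_j=\cN^*(e_{ij}),\qquad L_i^*K_j=\delta_{ij}I,\qquad
L_i^*L_j=\frac bt\,\delta_{ij}I.
\end{equation}
For $x\in\cL(A)$ and $X\in\cL(B)$ set
\begin{align*}
\Lambda(x)&=\sum_{j=1}^b\Bigl(K_jxL_j^*+L_jxK_j^*-\frac1bL_jxL_j^*\Bigr),\\
\cJ(X)&=\frac{\Tr X}b\,I+\Lambda(\Delta^*(X)).
\end{align*}
The map $\cJ$ is linear and unital, and it preserves adjoints. It remains to
check \eqref{eq:lift}.

By \eqref{eq:KL} and $\cD^*(e_{ji})=\delta_{ij}I/b$, we have
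$$\Lambda(x)K_i=K_ix+\sum_jL_j\,x\,\Delta^*(e_{ji}).$$
Consequently
\begin{equation}\label{eq:JV}
\cJ(X)V=V\cN^*(X)+Z(\Delta^*(X)),\qquad
Z(x)=\sum_{i,j}|i\rangle\otimes L_j\,x\,\Delta^*(e_{ji}).
\end{equation}
The two summands in $\cJ(X)V$ have orthogonal ranges, because
$$V^*Z(x)=\sum_{i,j}K_i^*L_j\,x\,\Delta^*(e_{ji})=x\,\Delta^*(I)=0.$$

Choose an orthonormal basis $F_0,\dots,F_{b^2-1}$ of $\cL(B)$ with
$F_0=I/\sqrt b$. Given $X=\sum_mF_m\otimes r_m\in\cL(B\otimes R)$ and
$\psi\in A\otimes R$, put
$$\psi_m=r_m\psi,\qquad x_m=\Delta^*(F_m),\qquad
\kappa=\sum_{m\ge1}\|\psi_m\|^2.$$
Observe that $x_0=0$. Define a linear map $\Theta:\cL(A)\to A\otimes R$ by
$$\Theta(y)=\sum_{m\ge1}x_m\,y\,\psi_m.$$
From \eqref{eq:JV} and the last relation in \eqref{eq:KL} we obtain
\begin{equation}\label{eq:eve1}
\|\cJ_R(X)V\psi\|^2=\|\cN_R^*(X)\psi\|^2
+\frac bt\sum_{i,j}\|\Theta(\Delta^*(e_{ji}))\|^2.
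\end{equation}
The sum is the squared Hilbert--Schmidt norm of the linear map
$\Theta\circ\Delta^*$. It is therefore at most
$\lambda^2\sum_{\alpha,\beta}\|\Theta(e_{\alpha\beta})\|^2$, where
$e_{\alpha\beta}$ are the matrix units of $\cL(A)$. Let $\psi_m(\beta,r)$ be
the coordinates of $\psi_m$ in a product basis of $A\otimes R$. Summing over
$\alpha$ first, we find
$$\sum_{\alpha,\beta}\|\Theta(e_{\alpha\beta})\|^2
=\sum_{\beta,r}\Bigl\|\Delta^*\Bigl(\sum_{m\ge1}\psi_m(\beta,r)F_m\Bigr)\Bigr\|_2^2
\le\lambda^2\kappa.$$
So \eqref{eq:eve1} gives the following bound for the environment:
\begin{equation}\label{eq:eve}
\|\cJ_R(X)V\psi\|^2\le\|\cN_R^*(X)\psi\|^2+\frac bt\,\lambda^4\kappa.
\end{equation}

We turn to the receiver. Since $\cD_R^*(X)\psi=\psi_0/\sqrt b$, we have
$$\|XV_0\psi\|^2=\frac1b\sum_{m\ge0}\|\psi_m\|^2
=\|\cD_R^*(X)\psi\|^2+\frac\kappa b.$$
Also $\|XV_1\psi\|\ge\|V_1^*XV_1\psi\|=\|\cM_R^*(X)\psi\|$. By convexity of the
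squared norm,
\begin{equation}\label{eq:bob}
\|XV\psi\|^2=t\|XV_0\psi\|^2+(1-t)\|XV_1\psi\|^2
\ge\|\cN_R^*(X)\psi\|^2+\frac tb\,\kappa.
\end{equation}
Condition \eqref{eq:criterion} says exactly that $(b/t)\lambda^4\le t/b$. So
\eqref{eq:eve} and \eqref{eq:bob} imply \eqref{eq:lift}. The theorem follows
from Lemma~\ref{lem:lift} and \eqref{eq:zero}. \qed

\subsection{Proof of Theorem \ref{thm:threshold}}
Let $G_1,\dots,G_k$ be independent $d\times d$ standard Gaussian matrices,
each divided by $\sqrt{dk}$, and put $S=\sum_iG_i^*G_i$. The polar part of a
Gaussian matrix is Haar distributed. We may therefore take
$M_i=G_iS^{-1/2}$ as the Kraus operators of $\cM$. By \eqref{eq:sing},
\begin{equation}\label{eq:S}
\|S^{1/2}-I\|\le C/\sqrt k
\end{equation}
with probability at least $1-2e^{-d}$.

The next estimate is known in various forms; for the expansion of random
channels see \cite{Hastings}. The proof by the Wick formula follows
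\cite{HT} and \cite{Pisier}.

\begin{lemma}\label{lem:wick}
With probability at least $1-2e^{-2d}$, each of the block matrices
$\sum_iG_i\otimes\overline{G_i}$ and $\sum_i\overline{G_i}\otimes G_i^T$ is
within $C/\sqrt k$ of its expectation in operator norm.
\end{lemma}

\begin{proof}
Let $Y_i,Y_i'$ be independent $d\times d$ standard Gaussian matrices, and put
$X=\sum_{i\le k}Y_i\otimes Y_i'$. The Wick formula gives
$$\mu(\mathbf i,\mathbf j):=\EE\Tr(Y_{i_1}Y_{j_1}^*\cdots Y_{i_p}Y_{j_p}^*)
=\sum_{\pi\in S_p}w(\pi)\prod_{s=1}^p\delta_{i_s,j_{\pi(s)}},$$
where $w(\pi)$ is a power of $d$ which does not depend on
$\mathbf i,\mathbf j$. Put $\mu_p=\sum_\pi w(\pi)=\EE\Tr(Y_1Y_1^*)^p$. Then
$0\le\mu(\mathbf i,\mathbf j)\le\mu_p$, and
$\sum_{\mathbf i,\mathbf j}\mu(\mathbf i,\mathbf j)=k^p\mu_p$. Hence
$$\EE\Tr(XX^*)^p=\sum_{\mathbf i,\mathbf j}\mu(\mathbf i,\mathbf j)^2\le k^p\mu_p^2.$$
Take $p=d$. By \eqref{eq:sing} we have $\mu_d\le d\,(Cd)^d$, so
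$(\EE\|X\|^{2d})^{1/(2d)}\le Cd\sqrt k$. The decoupled versions of both
matrices in the lemma have the law of $X/(dk)$. Now apply \eqref{eq:dec} with
$q=2d$, and then Markov's inequality.
\end{proof}

Put $\cG(\rho)=\sum_iG_i\rho G_i^*$ and $\cR(\rho)=S^{-1/2}\rho S^{-1/2}$. The
matrix of $\cG$ is $\sum_iG_i\otimes\overline{G_i}$, and $\EE\cG=\cD$.
Furthermore $\|\cD\|_{2\to2}=1$ and
$$\cM-\cD=(\cG-\cD)\circ\cR+\cD\circ(\cR-\id).$$
For $k$ larger than an absolute constant, \eqref{eq:S} and
Lemma~\ref{lem:wick} give
\begin{equation}\label{eq:gap}
\|\cM_t-\cD\|_{2\to2}\le\|\cM-\cD\|_{2\to2}\le C_1/\sqrt k
\end{equation}
with probability at least $1-4e^{-d}$, where $C_1$ is absolute. Choose
$C_0\ge C_1^2$. If $k\ge C_0d/t$, then \eqref{eq:criterion} holds, and the
first part follows from Theorem~\ref{thm:criterion}.

For the second part use \eqref{eq:cap} with $\rho=I/d$. The right side of
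\eqref{eq:gap} is at most $1$, and $(\cM_t-\cD)(I/d)$ is traceless. So
$\Tr\cM_t(I/d)^2\le2/d$, which implies $H(\cM_t(I/d))\ge\log d-1$. The entropy
of $\cM_t^c(I/d)$ equals that of the Choi state of $\cM_t$. This state is a
mixture of a state of rank at most $k$ and the maximally mixed state, with
weights $1-t$ and $t$. Its entropy is therefore at most
$\log k+2t\log d+1$. \qed

\subsection{Proof of Theorem \ref{thm:far}}
All estimates in this proof hold with probability tending to one. Let $W$ be
the $d^2\times k$ matrix with columns $\vect G_i\in B\otimes A$. Let $\Pi$ be
the orthogonal projection onto its range. By \eqref{eq:sing} and $k=o(d^2)$,
\begin{equation}\label{eq:W}
\|(W^*W)^{-1}\|\le2k/d.
\end{equation}
We use $\Pi$ as a test on Choi states. By \eqref{eq:S},
$$\frac1d\sum_i\|M_i-G_i\|_2^2=\frac1d\Tr(I-S^{1/2})^2\le\frac Ck.$$
So the Choi state $\omega$ of $\cM_t$ satisfies $\Tr\Pi\omega\ge1-t-C/k$. The
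distance between two channels is at least the difference of their
probabilities of passing the test. It remains to bound $\Tr\Pi\sigma$ for the
Choi states $\sigma$ of the two classes.

Suppose first that $\sigma^\Gamma\ge0$. Up to a permutation of the columns,
$(WW^*)^\Gamma$ is the second matrix of Lemma~\ref{lem:wick}. Its expectation
is $I/d$. By \eqref{eq:W} we have $\Pi\le(2k/d)WW^*$, and so
$$\Tr\Pi\sigma\le\frac{2k}d\|(WW^*)^\Gamma\|
\le\frac{2k}d\Bigl(\frac1d+\frac C{\sqrt k}\Bigr)=o(1).$$

Suppose next that $\sigma$ comes from an antidegradable channel. Applying the
antidegrading channel to the environment gives a state on
$B_1\otimes B_2\otimes A$ whose marginals on $B_1A$ and $B_2A$ both equal
$\sigma$. Let $\Pi_1,\Pi_2$ and $W_1,W_2$ denote $\Pi$ and $W$ placed on these
two pairs of factors and tensored with the identity on the third. Then
\begin{equation}\label{eq:ext}
2\Tr\Pi\sigma\le\|\Pi_1+\Pi_2\|\le1+\|\Pi_2\Pi_1\|,\qquad
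\|\Pi_2\Pi_1\|\le\|(W^*W)^{-1}\|\,\|W_2^*W_1\|.
\end{equation}
The last matrix has entries
\begin{equation}\label{eq:W2W1}
(W_2^*W_1)_{(i,\beta_1),(j,\beta_2)}
=\sum_{\alpha=1}^dG_j(\beta_1,\alpha)\overline{G_i(\beta_2,\alpha)},
\end{equation}
and its expectation is $I/k$. Up to a permutation of the indices, its
decoupled version is $X/(dk)$ with
$X=\sum_{\alpha\le d}Y_\alpha\otimes Y'_\alpha$. Here $Y_\alpha$ and
$Y'_\alpha$ are independent standard Gaussian matrices of sizes $d\times k$
and $k\times d$. Conditionally on the $Y'_\alpha$,
$$\|\EE XX^*\|=k\Bigl\|\sum_\alpha Y'_\alpha Y_\alpha'^*\Bigr\|,\qquad
\|\EE X^*X\|=d\Bigl\|\sum_\alpha Y_\alpha'^*Y'_\alpha\Bigr\|.$$
By \eqref{eq:sing}, both quantities have expectation at most $Cd^2k$. So
\eqref{eq:nck} and \eqref{eq:dec} give
$$\frac kd\,\EE\|W_2^*W_1\|\le\frac1d+\frac{C\sqrt{k\log d}}d=o(1).$$
Together with \eqref{eq:W} and \eqref{eq:ext}, this shows that
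\begin{equation}\label{eq:angle}
\|\Pi_2\Pi_1\|=o(1),
\end{equation}
and hence that $\Tr\Pi\sigma\le1/2+o(1)$. \qed

\subsection{Proof of Theorem \ref{thm:noiseless}}
We construct two inputs whose outputs have nested supports for the
environment but not for the receiver. The use of such an asymmetry is due to
Siddhu \cite{Siddhu}; see also \cite{SinghDatta}. It was applied to the
activation of private capacity in \cite{ZhuWang2}.

Let $\cK$ be the span of the $M_i$. Write the isometry of $\cM$ as
$$V=\sum_iM_i\otimes|i\rangle=\sum_j|j\rangle\otimes K_j,$$
so that the $K_j:A\to E$ are Kraus operators of $\cM^c$. By \eqref{eq:angle}
we may assume that the ranges of $\Pi_1$ and $\Pi_2$ meet only in $0$. We
claim that, for every linear map $T:E\to B$,
\begin{equation}\label{eq:rigid}
TK_l\in\cK\ \text{ for all }l\quad\Longrightarrow\quad TK_l=0\ \text{ for all }l.
\end{equation}
Indeed, consider
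$$(I\otimes T)V=\sum_iM_i\otimes T|i\rangle=\sum_l|l\rangle\otimes TK_l.$$
After multiplication by $S^{1/2}$ on the right, the first expression is a
vector in the range of $\Pi_1$ and the second is a vector in the range of
$\Pi_2$. So both vanish.

Let $\Sigma$ be the space of tuples $(u,(u_{jl})_{j,l\le d})$ of vectors in
$A$ which solve
\begin{equation}\label{eq:system}
K_ju=\sum_lK_lu_{jl}\qquad(j=1,\dots,d).
\end{equation}
Let $R$ be the dual space of $\Sigma$, with any inner product. Its dimension
is at most $d+d^3$. The coordinate maps $\Sigma\to A$ are vectors
$\phi,\phi_{jl}\in A\otimes R$, and $K_j\phi=\sum_lK_l\phi_{jl}$. The vectors
$\phi$ and $\phi_{jj}$ are nonzero, since $u_{jl}=\delta_{jl}u$ solves
\eqref{eq:system} for every $u$. Let $\rho$ and $\sigma$ be the states
proportional to $|\phi\rangle\langle\phi|$ and
$\sum_{j,l}|\phi_{jl}\rangle\langle\phi_{jl}|$. By construction,
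$$\supp\cM_R^c(\rho)\subseteq\supp\cM_R^c(\sigma).$$

Suppose that the same inclusion held for $\cM_R$. Then
$M_1\phi=\sum_{j,l}N_{jl}\phi_{jl}$ for some $N_{jl}\in\cK$. Thus the linear
expression $M_1u-\sum N_{jl}u_{jl}$ vanishes on all solutions of
\eqref{eq:system}. It must then be of the form
$$\sum_jT_j\Bigl(K_ju-\sum_lK_lu_{jl}\Bigr),\qquad T_j:E\to B.$$
Comparing coefficients gives $T_jK_l=N_{jl}\in\cK$ and $M_1=\sum_jT_jK_j$. By
\eqref{eq:rigid} we get $M_1=0$, which is almost surely false.

Now send $A$ through $\cM$ and $R$ through $\cE$. Let $\rho_B,\sigma_B$ and
$\rho_E,\sigma_E$ be the resulting states of the receiver and of the
environment. Each party obtains $R$ with probability $1/2$, and inclusions of
supports survive a partial trace. Hence $D(\rho_E\|\sigma_E)<\infty$, while
$D(\rho_B\|\sigma_B)=\infty$. Use $\rho$ with probability $\ee$, and $\sigma$
otherwise. Then
$$I(U;E)\le\ee D(\rho_E\|\sigma_E),\qquad
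I(U;B)\ge\ee D(\rho_B\|(1-\ee)\sigma_B+\ee\rho_B).$$
By lower semicontinuity, the last relative entropy tends to infinity as
$\ee\to0$. So $I(U;B)>I(U;E)$ for small $\ee$, and \eqref{eq:cap} gives
$P(\cM\otimes\cE)>0$. \qed

\section{Results and Discussion}\label{sec:results}
We apply Theorem~\ref{thm:criterion} to two deterministic channels, and then
comment on its range.

\subsection{The depolarizing channel}
Let $\cM$ be the identity on $\CC^d$. Then $\|\cM_t-\cD\|_{2\to2}=1-t$, and
\eqref{eq:criterion} becomes $d(1-t)^2\le t$. This channel is already
antidegradable for $t\ge1/2$, so nothing new is obtained. The criterion is
useful when the channel contracts all traceless operators strongly, although
the noise is weak.

\subsection{Errors on a parabola}
Let $d$ be an odd prime and $\zeta=e^{2\pi i/d}$. With indices modulo $d$,
put
$$U_x|u\rangle=\zeta^{x^2u}|u+x\rangle,\qquad
\cN(\rho)=\frac3{5d}\sum_xU_x\rho U_x^*+\frac25\,\cD(\rho).$$
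We claim that $Q(\cN)=P(\cN)=0$, and that for $d>2500$ this channel is
neither PPT nor antidegradable.

The Weyl operators form an orthogonal eigenbasis of $\cN-\cD$. The eigenvalue
of the identity is $0$. The other eigenvalues are
$\frac3{5d}\sum_x\zeta^{\alpha x+\beta x^2}$ with $(\alpha,\beta)\ne(0,0)$.
These Gauss sums have modulus at most $\sqrt d$. So
$d\|\cN-\cD\|_{2\to2}^2\le9/25<2/5$, and Theorem~\ref{thm:criterion} applies.

For the second claim, repeat the proof of Theorem~\ref{thm:far} with
$G_x=U_x/\sqrt d$. Now $W^*W=I$ and $\Tr\Pi\omega\ge3/5$. The operator
$\frac1d\sum_x\overline{U_x}\otimes U_x^T$ preserves the sum $m$ of the two
indices. On each of the resulting blocks its entries are
$$d^{-1}\zeta^{(u-u')^2(u+u'-m)}.$$
By \eqref{eq:W2W1}, the blocks of $W_2^*W_1$ are $U_yU_x^*/d$, and
$U_yU_x^*=\zeta^{xy(x-y)}U_x^*U_y$. So $W_2^*W_1$ has the same norm as the
matrix with entries $d^{-1}\zeta^{xy(x-y)}$.

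In both $d\times d$ matrices the columns have squared norm $1/d$. The inner
product of two distinct columns is a quadratic Gauss sum divided by $d^2$,
and so has modulus $d^{-3/2}$. Both norms are thus at most
$\sqrt2\,d^{-1/4}$, which is less than $1/5$ for $d>2500$. It follows that
$\Tr\Pi\sigma<1/5$ for PPT channels and $\Tr\Pi\sigma<3/5$ for antidegradable
channels. This proves the claim.

\subsection{General remarks on the criterion}
Condition \eqref{eq:criterion} is easy to test. The largest admissible $t$ is
$b$ times the smallest eigenvalue of the unnormalized Choi matrix of $\cN$,
and the left side requires one singular value.

The power of $b$ in \eqref{eq:criterion} is optimal. Fix $0<\ee<1$, and take
$k=\lceil d^{1-\ee/2}\rceil$ and $t=1/\log d$. For large $d$,
\eqref{eq:gap} gives $d^{1-\ee}\|\cM_t-\cD\|_{2\to2}^2\le t$. Yet the
capacity is positive by the second part of Theorem~\ref{thm:threshold}.

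\subsection{General remarks on the noiseless case}
Theorem~\ref{thm:threshold} places the Haar channel $\cM$ itself within
distance $C_0d/k$ of a channel of zero capacity. We have not proved that
$Q(\cM)=0$ for $d\le k\ll d^2$, and this remains open. By
Theorem~\ref{thm:noiseless} and \eqref{eq:zero}, the relation
$\cM\preceq\cM^c$ is false for $k\ll d^2/\log d$ with $k\to\infty$. A proof
for $t=0$ would therefore need an argument which does not survive tensoring
with an erasure channel.

\section{Conclusion}\label{sec:conclusion}
A channel which is a sufficiently good quantum expander has zero quantum and
private capacity after a small amount of depolarizing noise. For weakly noisy
Haar random channels this places the threshold for quantum communication at
$d^{1+o(1)}$ Kraus operators. Between this threshold and $d^2/\log d$, the
typical channel has zero capacity while lying far from all PPT and all
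antidegradable channels.

\end{document}
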